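\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{Slice genus and ribbon genus of links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a five-component link which bounds a smooth surface of Euler characteristic $1$ in the four-ball, but bounds no ribbon surface of Euler characteristic greater than $-1$. The extension of the slice-ribbon conjecture from disks to arbitrary surfaces is therefore false for links. We show that the gap can be arbitrarily large, and that it persists when each component is required to bound its own surface. Our obstruction also excludes locally flat homotopy-ribbon surfaces. It comes from an equation which has no solution in a free group, but has one in the group of a nonstandard pair of slice disks for the unlink. We do not settle the original conjecture for disks, or the genus question for knots.
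\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

The slice-ribbon conjecture goes back to a question of Fox \cite{FoxProblems}. It has been verified for several families of knots \cite{Lisca, GJ}, and a number of potential counterexamples have been proposed; see \cite{Miyazaki, GST} and the recent survey \cite{Manolescu}. One candidate, the $(2,1)$-cable of the figure-eight, was eliminated in \cite{DKMPS} using the equivariant knot Floer theory of Dai-Mallick-Stoffregen \cite{DMS}. That theory was first used to show that requiring a slice surface to be \emph{symmetric} can raise its genus by an arbitrarily large amount (see also \cite{BI, MP}). In this article we prove that, for links, the same is true of requiring the surface to be \emph{ribbon}.

For an oriented link $L$ in $S^3$, let $\chi_4(L)$ be the largest Euler characteristic of a smooth oriented surface in $B^4$ which has boundary $L$ and no closed components. Let $\chi_r(L)$ be the same maximum taken over ribbon surfaces; see \cite{Rudolph83, Rudolph93, Eisermann} for background. An $n$-component link is slice precisely when $\chi_4 = n$, and ribbon precisely when $\chi_r = n$. The natural extension of the slice-ribbon conjecture to surfaces asserts that $\chi_r = \chi_4$ always holds. In other words, local maxima should never be needed to build an optimal surface. We show that this is false:

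\begin{theorem}\label{thm:1.1}
There is a five-component link $L$ in $S^3$ with
\[
\chi_4(L) = 1 \quad \text{and} \quad \chi_r(L) = -1.
\]
More precisely, $L$ bounds a smoothly embedded disjoint union of two disks and a pair of pants in $B^4$. However, for every locally flat slice surface $\Sigma$ for $L$ with $\chi(\Sigma) > -1$, the map $\pi_1(S^3 - L) \rightarrow \pi_1(B^4 - \Sigma)$ fails to be surjective.
\end{theorem}

\noindent
The link $L$ is explicit; see Definition~\ref{def:L} and Figure~\ref{fig:L}. The four-ball here is the standard one. We know of no earlier example of a link with $\chi_r \neq \chi_4$.

\subsection{Ribbon genus bounds}\label{sec:1.1}

Following Casson-Gordon \cite{CG}, call a locally flat slice surface $\Sigma$ for $L$ \emph{homotopy-ribbon} if $\pi_1(S^3 - L) \rightarrow \pi_1(B^4 - \Sigma)$ is onto. Write $\chi_h(L)$ for the largest Euler characteristic of such a surface. Ribbon surfaces are homotopy-ribbon, so $\chi_r \leq \chi_h$. The gap in Theorem~\ref{thm:1.1} grows under split union:

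\begin{theorem}\label{thm:1.2}
Let $mL$ be the split union of $m$ copies of $L$. Then
\[
\chi_4(mL) = m \quad \text{and} \quad \chi_r(mL) \leq \chi_h(mL) \leq 0.
\]
\end{theorem}

There is a second standard way to extend the slice genus to links. Suppose that all pairwise linking numbers vanish, and consider slice surfaces in which every component has exactly one boundary circle. Let $g_4$ be the least total genus of a smooth surface of this kind, so that $g_4 = 0$ precisely for slice links. Define $g_r$ and $g_h$ in the same way using ribbon and homotopy-ribbon surfaces. Here we obtain a multiplicative gap:

\begin{theorem}\label{thm:1.3}
For each $N \geq 1$, there is a link $L_N$ with vanishing pairwise linking numbers such that
\[
g_4(L_N) \leq 2N \quad \text{and} \quad 3N - 51 \leq g_h(L_N) \leq g_r(L_N) \leq 3N.
\]
\end{theorem}

\subsection{Applications}\label{sec:1.2}

The slice-ribbon conjecture is equivalent to the statement that a knot concordant to a ribbon knot is itself ribbon. The corresponding statement for surfaces fails:

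\begin{corollary}\label{cor:1.4}
None of $\chi_r$, $\chi_h$, $g_r$ and $g_h$ is an invariant of smooth link concordance.
\end{corollary}

One can also compare slice and ribbon surfaces in the presence of a symmetry. For periodic links, the two notions again differ:

\begin{corollary}\label{cor:1.5}
For each $m \geq 2$, there is an $m$-periodic link which bounds a smooth surface of Euler characteristic $m$ that is invariant under the linear rotation of $B^4$, but which bounds no ribbon surface of positive Euler characteristic, invariant or not.
\end{corollary}

\subsection{Algebraic formalism}\label{sec:1.3}

Both halves of Theorem~\ref{thm:1.1} come from the equation
\begin{equation}\label{eq:main}
s^2 = x s y,
\end{equation}
in which $s$ is the unknown and $x, y$ form a basis for a free group $F$. This equation has no solution in $F$. However, the exponent sum of $s$ in $s^2(xsy)^{-1}$ is one. As a result, the group obtained from $F$ by adjoining a solution is the group of a pair of slice disks for the two-component unlink $U$.

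Our link $L$ consists of $U$ together with three knots which are null-homotopic in $S^3 - U$. Ordinary linking numbers force any optimal surface for $L$ to consist of two disks $\Delta$ bounded by $U$ and a pair of pants $S$. The arcs which run across $S$ between its boundary circles determine elements of $\pi_1(B^4 - \Delta)$. These play the role of unknowns, and linking numbers in the universal cover of $S^3 - U$ impose equations on them. We arrange for these equations to be a variant of \eqref{eq:main}. If the surface is ribbon, then $\pi_1(B^4 - \Delta) = F$ and there is no solution. The general form of this obstruction is Theorem~\ref{thm:obstruction}. On the other hand, once a solution has been adjoined, a single surgery produces the desired pair of pants.

\subsection{Relation to other work}\label{sec:1.4}

The ingredients are classical. The surjectivity condition for ribbon surfaces was exploited by Gordon \cite{Gordon} and Casson-Gordon \cite{CG}. Linking numbers with values in a group ring are a form of Wall's intersection numbers \cite{Wall}; see Schneiderman \cite{Schneiderman}. Over the infinite cyclic group, they underlie the $\eta$-function of Kojima-Yamasaki \cite{KY} and Sakuma's equivariant concordance invariant \cite{Sakuma}. The principle that a link concordance can adjoin solutions of equations such as \eqref{eq:main} is due to Levine \cite{Levine}; see also Cochran-Levine \cite{CL}. We recognize the four-ball by replacing a homotopy of a circle with an isotopy, as in the work of Mazur \cite{Mazur}. Our contribution is a link for which every optimal surface is forced to solve such an equation.

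\begin{remark}
Our results do not disprove the slice-ribbon conjecture itself, either for knots or for links. They also do not decide whether $g_r = g_4$ for knots. The argument needs some components of the surface to be disks, in order to control the fundamental group. It needs other components not to be disks, in order to supply the unknowns.
\end{remark}

\subsection*{Organization}
Section~\ref{sec:2} fixes conventions and reviews linking numbers over a free group. In Section~\ref{sec:3}, we define $L$ and construct its slice surfaces. Section~\ref{sec:4} contains the obstruction to homotopy-ribbon surfaces. We prove Theorems~\ref{thm:1.1} and \ref{thm:1.2} and Corollary~\ref{cor:1.5} in Section~\ref{sec:5}. Theorem~\ref{thm:1.3} and Corollary~\ref{cor:1.4} are proved in Section~\ref{sec:6}.

\section{Background and algebraic formalism}\label{sec:2}

\subsection{Slice and ribbon surfaces}\label{sec:2.1}

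All links are oriented, and $-L$ denotes the mirror of $L$ with reversed orientation. A \emph{slice surface} for $L$ is a compact, oriented, properly embedded, locally flat surface in $B^4$ with oriented boundary $L$ and no closed components. Such a surface has a normal bundle \cite[Section 9.3]{FQ}. If it has $c$ components and total genus $g$, and $L$ has $n$ components, then
\begin{equation}\label{eq:chi}
\chi = 2c - 2g - n.
\end{equation}

A smooth slice surface is \emph{ribbon} if, after an isotopy rel boundary, the radial function restricts to a Morse function with no interior local maxima. The exterior of a ribbon surface is built from the exterior of its boundary using handles of index at least two \cite[Section 6.2]{GS}. Hence ribbon surfaces are homotopy-ribbon. Attaching bands to a ribbon surface in an outer collar of $B^4$ preserves the ribbon property, as does replacing a component by nearby parallel copies.

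\begin{lemma}\label{lem:sub}
Let $\Sigma$ be a slice surface, and let $\Sigma'$ be a union of components of $\Sigma$.
\begin{enumerate}
\item The total linking number of $\partial \Sigma'$ with $\partial(\Sigma - \Sigma')$ is zero.
\item If $\Sigma$ is homotopy-ribbon, then so is $\Sigma'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The linking number in (1) is the intersection number of two disjoint surfaces. For (2), the map $\pi_1(B^4 - \Sigma) \rightarrow \pi_1(B^4 - \Sigma')$ is onto by general position. Thus $\pi_1(S^3 - \partial \Sigma)$ surjects onto $\pi_1(B^4 - \Sigma')$, and this surjection factors through $\pi_1(S^3 - \partial \Sigma')$.
\end{proof}

\subsection{Equivariant linking numbers}\label{sec:2.2}

Let $U$ be a nonempty unlink with exterior $M$. The group $F = \pi_1(M)$ is free on a set of meridians, and acts on the left on the universal cover $\wt{M}$. Since $H_1(\wt{M}) = 0$, any two disjoint compact $1$-cycles in $\wt{M}$ have a linking number: choose a compact $2$-chain bounded by the first and intersect it with the second. This pairing is symmetric and $F$-invariant.

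\begin{definition}\label{def:lambda}
A \emph{based knot} is a null-homotopic knot $J \subset M$ together with a lift $\wt{J} \subset \wt{M}$. For disjoint based knots $J$ and $J'$, set
\[
\lambda(J, J') = \sum_{g \in F} \lk(\wt{J}, g\wt{J}') \, g \in \Z[F].
\]
Define $\lambda(J, J)$ by the same formula, omitting the term $g = 1$.
\end{definition}

The sum is finite. For $J \neq J'$, its coefficients add up to the ordinary linking number of $J$ and $J'$. Note that for $z, z' \in F$,
\begin{equation}\label{eq:translate}
\lk(z\wt{J}, gz'\wt{J}') = \text{the coefficient of $g$ in } z \, \lambda(J, J') \, z'^{-1},
\end{equation}
provided the two curves on the left are distinct. If $J$ and $J'$ lie in a ball in $M$ and are based using the same lift of that ball, then $\lambda(J, J') = \lk(J, J')$ and $\lambda(J, J) = 0$.

We will build knots by \emph{fusion}, meaning that $k$ knots are joined into one using $k - 1$ bands. Bands always lie in $M$, respect orientations, are disjoint from each other, and meet the link at hand only in their attaching arcs. A fusion $J$ of based knots $J_1, \dots, J_k$ is null-homotopic, and any lift $\wt{J}$ is a fusion of translates $g_1\wt{J}_1, \dots, g_k\wt{J}_k$. We call $(g_1, \dots, g_k)$ the \emph{band words} of the based knot $J$. Any tuple of band words can be realized by choosing the bands and the lift appropriately.

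\begin{lemma}\label{lem:bands}
Let $J$ and $J'$ be disjoint fusions of based knots $J_a$ and $J'_b$, with band words $(g_a)$ and $(g'_b)$. Then
\[
\lambda(J, J') = \sum_{a, b} g_a \, \lambda(J_a, J'_b) \, (g'_b)^{-1}.
\]
When $J = J'$, the same formula holds except possibly for the coefficient of $1$.
\end{lemma}
\begin{proof}
The lifted bands give a homology from $\wt{J}$ to $\sum g_a \wt{J}_a$, and a homology from $g\wt{J}'$ to $\sum g g'_b \wt{J}'_b$. If $\wt{J} \neq g \wt{J}'$, then the curves and bands involved in the first homology are disjoint from those involved in the second. The claim now follows from \eqref{eq:translate}.
\end{proof}

\subsection{Subgroups of free groups}\label{sec:2.3}

Call finitely generated subgroups $G_1, \dots, G_k$ of $F$ \emph{independent} if the natural map $\bigoplus H_1(G_i; \Q) \rightarrow H_1(F; \Q)$ is injective. We record two standard facts.

\begin{lemma}\label{lem:independent}
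Let $G_1, \dots, G_k$ be independent. If $h_1 \cdots h_k = 1$ and each $h_i$ is conjugate to an element of $G_i$, then every $h_i$ is trivial.
\end{lemma}
\begin{proof}
Independence is preserved by conjugating each $G_i$, so we may assume $h_i \in G_i$. Choose a basis for each $G_i$, with $r$ elements in total. These generate a free group whose rank is at least $r$ by independence. They are therefore a basis for it. Thus the $G_i$ generate their free product.
\end{proof}

\begin{lemma}\label{lem:rank}
A free quotient of the fundamental group of a closed oriented surface of genus $g$ has rank at most $g$.
\end{lemma}
\begin{proof}
The first rational cohomology of the quotient injects into that of the surface. Its image is isotropic for the cup product.
\end{proof}

\section{Construction of the link and its slice surfaces}\label{sec:3}

\subsection{The link $L$}\label{sec:3.1}

Let $U = U_1 \cup U_2$ be the two-component unlink, and let $x$ and $y$ be meridians forming a basis for $F$. Fix any three-component link $\Lambda = A \cup B \cup C$ with
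\[
\lk(A, B) = -1, \qquad \lk(B, C) = 2, \qquad \lk(A, C) = 0.
\]
For instance, $\Lambda$ can be a connected sum of a Hopf link and a $(2,4)$-torus link. Write $-\Lambda = A' \cup B' \cup C'$; its linking numbers are the negatives of those of $\Lambda$. Place the split union $\Lambda \sqcup -\Lambda$ in a ball in $M$, and base all six components using one lift of this ball.

\begin{definition}\label{def:L}
Let $L = U \cup K_1 \cup K_2 \cup K_3$, where:
\begin{enumerate}
\item $K_1$ is a fusion of $A$ and $B$ with band words $(1, x)$;
\item $K_2$ is a fusion of $C$ and $A'$ with band words $(1, 1)$; and
\item $K_3$ is a fusion of $B'$ and $C'$ with band words $(1, y)$.
\end{enumerate}
Thus the first band passes through $U_1$ and the third passes through $U_2$, as in Figure~\ref{fig:L}. Any bands with these words may be used.
\end{definition}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[comp/.style={circle,draw,minimum size=8mm,inner sep=0pt}, band/.style={double,double distance=2pt}]
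\node[comp] (A) at (0,0) {$A$};
\node[comp] (B) at (1.8,0) {$B$};
\node[comp] (C) at (3.6,0) {$C$};
\node[comp] (Ap) at (6,0) {$A'$};
\node[comp] (Bp) at (7.8,0) {$B'$};
\node[comp] (Cp) at (9.6,0) {$C'$};
\draw[dotted,thick] (A) -- node[below] {\small $-1$} (B);
\draw[dotted,thick] (B) -- node[below] {\small $2$} (C);
\draw[dotted,thick] (Ap) -- node[below] {\small $1$} (Bp);
\draw[dotted,thick] (Bp) -- node[below] {\small $-2$} (Cp);
\draw[thick] (0.9,1.7) arc (90:270:0.16 and 0.4);
\draw[thick] (8.7,1.7) arc (90:270:0.16 and 0.4);
\draw[band] (A.north) .. controls (0,1.6) and (1.8,1.6) .. (B.north);
\draw[band] (C.east) -- (Ap.west);
\draw[band] (Bp.north) .. controls (7.8,1.6) and (9.6,1.6) .. (Cp.north);
\draw[thick] (0.9,0.9) arc (-90:90:0.16 and 0.4);
\draw[thick] (8.7,0.9) arc (-90:90:0.16 and 0.4);
\node at (0.9,2) {$U_1$};
\node at (8.7,2) {$U_2$};
\node at (1.8,-0.9) {$\Lambda$};
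\node at (7.8,-0.9) {$-\Lambda$};
\end{tikzpicture}
\caption{Schematic picture of $L$. Dotted lines record linking numbers, and double lines represent bands.}\label{fig:L}
\end{figure}

By Lemma~\ref{lem:bands}, the matrix with entries $\ell_{ab} = \lambda(K_a, K_b)$ is
\begin{equation}\label{eq:matrix}
(\ell_{ab}) =
\begin{pmatrix}
-x - x^{-1} & 2x & 0 \\
2x^{-1} & 0 & 1 \\
0 & 1 & -2y - 2y^{-1}
\end{pmatrix}.
\end{equation}
In particular, $\lk(K_1, K_2) = 2$ and $\lk(K_2, K_3) = 1$. All other linking numbers between components of $L$ are zero.

\subsection{Two slice surfaces}\label{sec:3.2}

We begin with the evident ribbon surface.

\begin{lemma}\label{lem:ribbon}
The link $L$ bounds a ribbon surface consisting of two disks with boundary $U$ and a connected genus-one surface with boundary $K_1 \cup K_2 \cup K_3$.
\end{lemma}
\begin{proof}
The split link $\Lambda \sqcup -\Lambda$ bounds the three annuli $\Lambda \times I \subset B^3 \times I$. These are ribbon, just as for the usual disk bounded by $J \# -J$. Add two standard disks for $U$, and attach the three bands in an outer collar. The bands join the annuli into a connected surface with three boundary circles and Euler characteristic $-3$.
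\end{proof}

We now remove the handle, at the cost of knotting the two disks.

\begin{theorem}\label{thm:construction}
The link $L$ bounds a smooth surface $\Delta \sqcup S$ in the standard four-ball, where $\Delta$ consists of two disks with boundary $U$, and $S$ is a pair of pants with boundary $K_1 \cup K_2 \cup K_3$.
\end{theorem}
\begin{proof}
We first build a surface in $B^4 \# (S^1 \times S^3)$. The three parts of the split link $U \sqcup \Lambda \sqcup -\Lambda$ lie in disjoint balls in $S^3$. Push these balls radially into $B^4$. Cap off $U$ by two standard disks $\Delta$, and let $\Lambda$ and $-\Lambda$ trace out annuli which end on the boundaries of two small disjoint four-balls. Delete the interiors of these four-balls to obtain a manifold $X_0$. Attaching the three bands in an outer collar gives a properly embedded oriented surface
\[
\Delta \sqcup P_1 \sqcup P_2 \sqcup P_3 \subset X_0
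\]
which meets the outer boundary in $L$. Each $P_a$ is a pair of pants with outer boundary $K_a$. The two inner boundary circles of $P_1$, $P_2$ and $P_3$ are $A \cup B$, $C \cup A'$ and $B' \cup C'$, respectively.

The two inner boundary spheres of $X_0$ contain the links $\Lambda$ and $-\Lambda$. Glue them together by a reflection which takes $A$, $B$, $C$ to $A'$, $B'$, $C'$, reversing the orientation of each. The result is an oriented manifold
\[
X_1 \cong B^4 \# (S^1 \times S^3),
\]
which contains $\Delta$ and the oriented surface $S_1 = P_1 \cup P_2 \cup P_3$. The three pairs of pants are glued in a cycle, so $S_1$ is connected and has genus one.

Choose a point on each of the three gluing circles. In each $P_a$, join the two chosen points by an embedded arc. These arcs form a simple closed curve $c$ in the interior of $S_1$. It is nonseparating, since it crosses each gluing circle exactly once. With a suitable orientation, $c$ passes
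\begin{itemize}
\item from $P_1$ to $P_2$, going from $A$ to $A'$;
\item from $P_2$ to $P_3$, going from $C$ to $C'$; and
\item from $P_3$ to $P_1$, going from $B'$ to $B$.
\end{itemize}
Thus $c$ crosses the gluing sphere twice in one direction and once in the other. It follows that $c$ generates $\pi_1(X_1) \cong \Z$.

Now perform surgery on the pair $(X_1, S_1)$ along $c$. Since $X_1$ and $S_1$ are orientable, $c$ has a tubular neighborhood, disjoint from $\Delta$, which is diffeomorphic as a pair to $(S^1 \times B^3, S^1 \times B^1)$. Replace it with $(B^2 \times S^2, B^2 \times S^0)$, and call the result $(X_2, S)$. The surface $S$ is obtained by compressing $S_1$ along $c$. Hence it is a pair of pants, and it is disjoint from $\Delta$.

It remains to identify $X_2$. For this purpose we forget the surfaces. Homotopic embedded circles in the interior of a four-manifold are isotopic, so $c$ is isotopic to the circle $S^1 \times \{\mathrm{pt}\}$ in the summand $S^1 \times S^3$. Surgery on this circle turns $S^1 \times S^3$ into $S^4$ for either framing, because the change of framing extends over the complementary $S^1 \times B^3$. Therefore $X_2$ is diffeomorphic to $B^4$ by a diffeomorphism which is the identity on the boundary.
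\end{proof}

\begin{remark}
The group $\pi_1(X_1 - \Delta)$ is free on $x$, $y$ and a loop $s$ which crosses the gluing sphere once. Reading along $c$ gives the word $s^2 y^{-1} s^{-1} x^{-1}$. Hence
\[
\pi_1(B^4 - \Delta) \cong \langle x, y, s \mid s^2 = xsy \rangle.
\]
This explains the role of \eqref{eq:main}, although we will not need it below.
\end{remark}

\section{The ribbon obstruction}\label{sec:4}

Throughout this section, $U$ is an arbitrary nonempty unlink with exterior $M$ and group $F$.

\subsection{Homotopy-ribbon disks for an unlink}\label{sec:4.1}

\begin{lemma}\label{lem:exterior}
Let $\Delta$ be a homotopy-ribbon union of disks with boundary $U$, and let $W$ be its exterior. Then inclusion induces an isomorphism $F \cong \pi_1(W)$. Moreover, every connected covering space $\wh{W}$ of $W$ has $H_2(\wh{W}) = 0$.
\end{lemma}
\begin{proof}
By Alexander duality, $H_1(M) \rightarrow H_1(W)$ is an isomorphism and $H_2(W) = 0$. Stallings' theorem \cite{Stallings} then says that $F \rightarrow \pi_1(W)$ induces an isomorphism modulo each term of the lower central series. Since $F$ is residually nilpotent, this map is injective. It is surjective by hypothesis.

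We next show that $\pi_2(W) = 0$. Write $R = \Z[F]$ and let $I \subset R$ be the augmentation ideal. The boundary of $W$ is connected and its fundamental group surjects onto $\pi_1(W)$, so $H_i(W, \partial W; R) = 0$ for $i \leq 1$. Poincar\'e duality and the universal coefficient theorem give
\[
\pi_2(W) \cong H^2(W, \partial W; R) \cong \Hom_R(H_2(W, \partial W; R), R),
\]
where the usual involution on $R$ converts right modules to left modules. In particular, each nonzero element of $\pi_2(W)$ is detected by some $R$-linear map $\pi_2(W) \rightarrow R$. On the other hand, both outer terms vanish in the exact sequence
\[
H_3(F) \longrightarrow \Z \otimes_R \pi_2(W) \longrightarrow H_2(W).
\]
Hence $\pi_2(W) = I \cdot \pi_2(W)$, and every $R$-linear map $\pi_2(W) \rightarrow R$ has image in $\bigcap_k I^k$. This intersection is zero because $F$ is free \cite{FoxCalculus}. Thus $\pi_2(W) = 0$.

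Finally, $\pi_2(\wh{W}) = 0$ implies $H_2(\wh{W}) \cong H_2(\pi_1(\wh{W}))$ by Hopf's theorem. The latter vanishes since $\pi_1(\wh{W})$ is free.
\end{proof}

\subsection{Linking numbers and double cosets}\label{sec:4.2}

We say that an element of $\Z[F]$ \emph{sums to zero} on a subset $Y \subset F$ if the coefficients of the elements of $Y$ add up to zero.

\begin{theorem}\label{thm:obstruction}
Let $K \subset M$ be a link whose components are based knots. Suppose that $U \cup K$ bounds a homotopy-ribbon surface $\Delta \sqcup S_1 \sqcup \dots \sqcup S_k$, where $\Delta$ is a union of disks with boundary $U$ and each $S_i$ is connected. Then there are subgroups $G_i \leq F$ with $\operatorname{rank} G_i \leq g(S_i)$, and an element $z_J \in F$ for each component $J$ of $K$, with the following property. For all $i$ and $j$, the element
\[
\xi_{ij} = \sum_{J \subset \partial S_i} \ \sum_{J' \subset \partial S_j} z_J \, \lambda(J, J') \, z_{J'}^{-1}
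\]
sums to zero on every double coset $G_i g G_j$, except possibly on $G_i$ itself when $i = j$. We may take $z_J = 1$ for one chosen boundary component $J$ of each $S_i$.
\end{theorem}
\begin{proof}
Let $W$ be the exterior of $\Delta$, chosen so as to contain the $S_i$. By Lemma~\ref{lem:exterior}, the universal cover $\wt{W}$ has deck group $F$, and the preimage of $M$ in $\wt{W}$ is $\wt{M}$.

Let $\wt{S}_i$ be the component of the preimage of $S_i$ which contains the preferred lift of the chosen boundary component. Let $G_i$ be its stabilizer. This is a conjugate of the image of $\pi_1(S_i)$ in $F$. The boundary circles of $S_i$ are null-homotopic, so $G_i$ is a free quotient of the group of a closed surface of genus $g(S_i)$. Lemma~\ref{lem:rank} gives the bound on its rank. For each $J \subset \partial S_i$, choose $z_J$ with $z_J \wt{J} \subset \partial \wt{S}_i$. The boundary circles of $\wt{S}_i$ are then the curves $h z_J \wt{J}$ with $h \in G_i$ and $J \subset \partial S_i$, and these are all distinct.

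Fix $i$, $j$ and $g$, with $g \notin G_i$ if $i = j$. Consider
\[
T = \bigcup_{h \in G_i} h g \wt{S}_j.
\]
This is a $G_i$-invariant union of components of the preimage of $S_j$, and it is disjoint from $\wt{S}_i$. Its boundary consists of the curves $h z_{J'} \wt{J}'$ with $h \in G_i g G_j$ and $J' \subset \partial S_j$. Choose a compact $2$-chain $D$ in $\wt{M}$ with
\[
\partial D = \sum_{J \subset \partial S_i} z_J \wt{J}.
\]
By \eqref{eq:translate}, the sum of the coefficients of $\xi_{ij}$ over $G_i g G_j$ is the intersection number $D \cdot \partial T$ in $\wt{M}$. We must show that this vanishes.

Pass to the quotient $\wh{W} = G_i \backslash \wt{W}$, and denote the images of $\wt{S}_i$, $T$ and $D$ by $\wh{S}$, $\wh{T}$ and $\wh{D}$. Then $\wh{S}$ is a compact copy of $S_i$, with $\partial \wh{S} = \partial \wh{D}$. The surface $\wh{T}$ is oriented, properly embedded and disjoint from $\wh{S}$. Its Thom class
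\[
\theta \in H^2(\wh{W}, \wh{W} - \wh{T})
\]
therefore vanishes on $\wh{S}$. Since $T$ is the full preimage of $\wh{T}$, the value of $\theta$ on $\wh{D}$ is $\pm D \cdot \partial T$. But $\wh{S} - \wh{D}$ is a cycle in $\wh{W}$, and it is null-homologous by Lemma~\ref{lem:exterior}. Hence $\theta$ vanishes on it, and $D \cdot \partial T = 0$.
\end{proof}

\section{Euler characteristic bounds}\label{sec:5}

\subsection{The equation}\label{sec:5.1}

Let $F$ be any free group with a basis containing $x$ and $y$. Write $\langle g \rangle = g + g^{-1} \in \Z[F]$. For $z = (z_1, z_2, z_3) \in F^3$, the matrix \eqref{eq:matrix} gives an element
\begin{equation}\label{eq:Q}
\begin{split}
Q(z) &= \sum_{a, b} z_a \, \ell_{ab} \, z_b^{-1} \\
&= -\langle z_1 x z_1^{-1} \rangle + \langle z_2 z_3^{-1} \rangle + 2 \langle z_1 x z_2^{-1} \rangle - 2 \langle z_3 y z_3^{-1} \rangle.
\end{split}
\end{equation}

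\begin{lemma}\label{lem:equation}
There is no $z \in F^3$ for which $Q(z) \in \Z \cdot 1$.
\end{lemma}
\begin{proof}
Suppose otherwise. Multiplying each $z_a$ on the left by $z_2^{-1}$ conjugates $Q(z)$, so we may assume that $z_2 = 1$.

The element $z_1 x z_1^{-1}$ is nontrivial and differs from its inverse. It thus has coefficient $-1$ in the first term of \eqref{eq:Q}. By parity, it must also occur in the second term, and then the first two terms cancel. The nontrivial element $z_3 y z_3^{-1}$ must now occur in the third term. Hence, for some choice of signs,
\[
z_3 = z_1 x^{\pm 1} z_1^{-1} \quad \text{and} \quad z_1 x = z_3 y^{\pm 1} z_3^{-1}.
\]

Map $F$ to the symmetric group on three letters by sending $x$ and $y$ to distinct transpositions and all other basis elements to the identity. We keep the same notation for the images. The signs are now irrelevant. The second equation shows that $z_1$ is an even permutation, so $z_1^3 = 1$ and $x z_1 x = z_1^{-1}$. The first equation then shows that $z_3$ is the transposition $z_1^2 x = z_1^{-1} x$. Substituting into the second gives
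\[
y = z_3 (z_1 x) z_3 = z_1^{-1} (x z_1 x) z_1^{-1} x = z_1^{-3} x = x,
\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:nopants}
The link $L$ does not bound a homotopy-ribbon surface consisting of two disks with boundary $U$ and a pair of pants with boundary $K_1 \cup K_2 \cup K_3$.
\end{lemma}
\begin{proof}
Suppose it does, and apply Theorem~\ref{thm:obstruction} with $k = 1$. The pair of pants has genus zero, so $G_1$ is trivial and its double cosets are single elements. We obtain $z \in F^3$ such that every coefficient of $\xi_{11} = Q(z)$ vanishes, except possibly that of $1$. This contradicts Lemma~\ref{lem:equation}.
\end{proof}

\subsection{Proofs of the bounds}\label{sec:5.2}

\begin{proof}[Proof of Theorem~\ref{thm:1.2}]
Divide each copy of $L$ into three \emph{blocks}, namely $U_1$, $U_2$ and $K_1 \cup K_2 \cup K_3$. Let $\Sigma$ be any slice surface for $mL$. All pairwise linking numbers in $mL$ are nonnegative. By Lemma~\ref{lem:sub}(1), two link components with positive linking number must therefore lie on the same component of $\Sigma$. Since $\lk(K_1, K_2)$ and $\lk(K_2, K_3)$ are positive, each block lies on a single component of $\Sigma$.

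Suppose that the $i$th component of $\Sigma$ has genus $g_i$ and contains $k_i \geq 1$ blocks. As $\sum k_i = 3m$, formula \eqref{eq:chi} becomes
\[
\chi(\Sigma) = m - \sum_i 2(k_i + g_i - 1).
\]
Thus $\chi(\Sigma) \leq m$. Theorem~\ref{thm:construction} provides a smooth surface attaining this bound, so $\chi_4(mL) = m$.

Now assume that $\Sigma$ is homotopy-ribbon. Call the $i$th component \emph{large} if $k_i + g_i \geq 2$. By Lemmas~\ref{lem:sub}(2) and \ref{lem:nopants}, every copy of $L$ has at least one block on a large component. The large components thus contain at least $m$ blocks in total. Each large component satisfies $2(k_i + g_i - 1) \geq k_i$, and so $\chi(\Sigma) \leq 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1.1}]
The disks and pair of pants are given by Theorem~\ref{thm:construction}. The case $m = 1$ of Theorem~\ref{thm:1.2} gives $\chi_4(L) = 1$ and $\chi_h(L) \leq 0$. By \eqref{eq:chi}, every slice surface for $L$ has odd Euler characteristic, so $\chi_h(L) \leq -1$. Finally, $\chi_r(L) \geq -1$ by Lemma~\ref{lem:ribbon}.
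\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:1.5}]
Choose a small half-ball around a point of $\partial B^4$ which is disjoint from its images under the nontrivial powers of a rotation of order $m$. Place the surface of Theorem~\ref{thm:construction} in this half-ball and take the union of its $m$ images. This is an invariant surface with boundary $mL$, so Theorem~\ref{thm:1.2} applies.
\end{proof}

\section{Genus bounds}\label{sec:6}

We now turn to Theorem~\ref{thm:1.3}. The links $L_N$ are obtained by taking many parallel copies of the pair of pants and fusing the three boundary circles of each copy. We will see that the resulting knots cannot bound homotopy-ribbon surfaces of small genus unless most of those surfaces give rise to the same triple $z \in F^3$.

\subsection{The links $L_N$}\label{sec:6.1}

Choose a framing of $K = K_1 \cup K_2 \cup K_3$. Let $K^1, \dots, K^N$ be parallel copies of $K$ with respect to this framing, based using lifts parallel to the $\wt{K}_a$. For $i \neq j$, we have
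\begin{equation}\label{eq:parallel}
\lambda(K^i_a, K^j_b) = \ell_{ab} + \delta_{ab} n_a,
\end{equation}
where $n_a$ is the linking number of $\wt{K}_a$ with its framed pushoff in $\wt{M}$. Adding a twist to the framing of $K_a$ changes $n_a$ by one. We may thus choose the framing so that
\[
(n_1, n_2, n_3) = (13, 13, -26).
\]
The coefficients of the entries of \eqref{eq:matrix} add up to zero, and so do the $n_a$. Hence $K$ has total linking number zero with its framed pushoff.

Enlarge $U$ to an unlink $U'$ by adding $2N$ unknots which are split from everything so far. From now on, $F$ denotes the group of $U'$, with meridian basis
\[
x, y, p_1, q_1, \dots, p_N, q_N.
\]
Equation \eqref{eq:parallel} continues to hold over this larger group. Indeed, the new universal cover contains disjoint punctured copies of the old one, and each lifted knot is null-homologous in the copy containing it.

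\begin{definition}\label{def:LN}
Let $J_i$ be a fusion of $K^i_1$, $K^i_2$ and $K^i_3$ with band words $(1, p_i, q_i)$, and set
\[
L'_N = U' \cup J_1 \cup \dots \cup J_N.
\]
Let $L_N$ be obtained from $L'_N$ by replacing each component of $U'$ with $3N$ untwisted parallel copies.
\end{definition}

\begin{lemma}\label{lem:upper}
The pairwise linking numbers of $L_N$ vanish, and we have $g_4(L_N) \leq 2N$ and $g_r(L_N) \leq 3N$.
\end{lemma}
\begin{proof}
Let $\Delta \sqcup S$ be the surface of Theorem~\ref{thm:construction}. Since $S$ is connected, the only obstruction to extending our framing of $K$ over its normal bundle is the relative Euler number. This is the total linking number of $K$ with its pushoff, which is zero. Hence $K^1, \dots, K^N$ bound disjoint parallel copies of $S$ in the complement of $\Delta$.

Add standard disks for the new components of $U'$, and attach the fusion bands in an outer collar. Each copy of $S$ acquires two bands and becomes a genus-two surface with boundary $J_i$. Replacing each disk by $3N$ parallel copies gives a slice surface for $L_N$ of total genus $2N$, in which every component has one boundary circle. In particular, the pairwise linking numbers vanish. Applying the same construction to the surface of Lemma~\ref{lem:ribbon} gives a ribbon surface of total genus $3N$.
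\end{proof}

\subsection{The lower bound}\label{sec:6.2}

\begin{lemma}\label{lem:lower}
Suppose that $L'_N$ bounds a homotopy-ribbon surface $\Delta \sqcup S_1 \sqcup \dots \sqcup S_N$, where $\Delta$ is a union of disks with boundary $U'$ and $\partial S_i = J_i$. Then at most $17$ of the $S_i$ have genus less than three.
\end{lemma}
\begin{proof}
Let $\mathcal{I}$ be the set of indices with $g(S_i) \leq 2$, and suppose that $|\mathcal{I}| \geq 18$. Theorem~\ref{thm:obstruction} provides subgroups $G_i$, of rank at most two for $i \in \mathcal{I}$, such that $\lambda(J_i, J_j)$ sums to zero on every double coset $G_i g G_j$ whenever $i \neq j$. Write $(g_{i1}, g_{i2}, g_{i3}) = (1, p_i, q_i)$. By Lemma~\ref{lem:bands} and \eqref{eq:parallel},
\begin{equation}\label{eq:JiJj}
\lambda(J_i, J_j) = 13 + 13\, p_i p_j^{-1} - 26\, q_i q_j^{-1} + \sum_{a, b} g_{ia} \, \ell_{ab} \, g_{jb}^{-1}.
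\end{equation}

\medskip
\noindent\emph{Step 1: the first three terms lie in one double coset.}
The absolute values of the coefficients in the final sum of \eqref{eq:JiJj} add up to at most $12$. On the other hand, any one or two of the numbers $13$, $13$, $-26$ have a sum of absolute value at least $13$. A double coset which contains one of $1$, $p_i p_j^{-1}$ and $q_i q_j^{-1}$ must therefore contain all three. That is,
\begin{equation}\label{eq:cosets}
p_i p_j^{-1} \in G_i G_j \quad \text{and} \quad q_i q_j^{-1} \in G_i G_j \qquad (i \neq j).
\end{equation}

\medskip
\noindent\emph{Step 2: most of the subgroups are independent.}
Let $V_i$ be the image of $H_1(G_i; \Q)$ in $H_1(F; \Q)$. By \eqref{eq:cosets}, the sum of the $V_i$ over $i \in \mathcal{I}$ contains $[p_i] - [p_j]$ and $[q_i] - [q_j]$ for all $i, j \in \mathcal{I}$. It thus has dimension at least $2|\mathcal{I}| - 2$. Form this sum by adding the $V_i$ one at a time. Each step raises the dimension by at most two, so at most two steps raise it by less than two. Discarding the corresponding indices leaves a subset $\mathcal{I}' \subset \mathcal{I}$, with $|\mathcal{I}'| \geq 16$, such that the subgroups $G_i$ for $i \in \mathcal{I}'$ are independent. All indices below lie in $\mathcal{I}'$.

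\medskip
\noindent\emph{Step 3: the surfaces share a triple $z$.}
Using \eqref{eq:cosets}, choose $h_{ij} \in G_i$ and $h_{ji} \in G_j$ for each unordered pair $\{i, j\}$ so that $p_i p_j^{-1} = h_{ij} h_{ji}^{-1}$. For distinct $i$, $j$, $k$, the identity $(p_i p_j^{-1})(p_j p_k^{-1})(p_k p_i^{-1}) = 1$ gives
\[
(h_{ik}^{-1} h_{ij}) (h_{ji}^{-1} h_{jk}) (h_{kj}^{-1} h_{ki}) = 1.
\]
The three factors lie in $G_i$, $G_j$ and $G_k$, so they are trivial by Lemma~\ref{lem:independent}. Hence $h_{ij} = h_i$ depends only on $i$, and it follows that $z_2 = h_i^{-1} p_i$ does not depend on $i$. The same argument applied to the $q_i$ produces an element $z_3$. Setting $z_1 = 1$, we have
\[
g_{ia} \in G_i z_a \quad \text{for all } i \in \mathcal{I}' \text{ and } a \in \{1, 2, 3\}.
\]
Replacing each $g_{ia}$ by $z_a$ and each $g_{jb}$ by $z_b$ in \eqref{eq:JiJj} does not change the double coset of any term. After this replacement, the first three terms cancel and the final sum becomes $Q(z)$. Thus $Q(z)$ sums to zero on every double coset $G_i g G_j$ with $i \neq j$.

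\medskip
\noindent\emph{Step 4: the contradiction.}
By Lemma~\ref{lem:equation}, $Q(z) \neq 0$. By \eqref{eq:Q}, its support has at most eight elements. Fix one of them, $\alpha$. For each pair $i \neq j$, the double coset $G_i \alpha G_j$ must contain a second element of the support, and there are at most seven possibilities for it. Since $\mathcal{I}'$ contains eight disjoint pairs, there are four distinct indices $i, j, k, l$ and an element $\beta \neq \alpha$ such that
\[
u_i \alpha u_j = \beta = u_k \alpha u_l,
\]
with each $u_t \in G_t$. Then
\[
u_k^{-1} \cdot u_i \cdot (\alpha u_j \alpha^{-1}) \cdot (\alpha u_l^{-1} \alpha^{-1}) = 1.
\]
By Lemma~\ref{lem:independent}, all four of the $u_t$ are trivial. Hence $\beta = \alpha$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1.3}]
The upper bounds are Lemma~\ref{lem:upper}. For the lower bound, let $\Sigma$ be a homotopy-ribbon surface for $L_N$ in which every component has one boundary circle. We may assume that its total genus is less than $3N$. Then in each family of $3N$ parallel unknots, at least one bounds a disk component of $\Sigma$. Keep one such disk from each family, together with the components bounded by the $J_i$. By Lemma~\ref{lem:sub}(2), this is a homotopy-ribbon surface for $L'_N$. Lemma~\ref{lem:lower} shows that its total genus is at least $3(N - 17)$.
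\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:1.4}]
We use the standard fact that if a link bounds a smooth slice surface $\Sigma$, then some concordant link bounds a ribbon surface diffeomorphic to $\Sigma$. To see this, arrange that the saddles of $\Sigma$ occur at a single level, above all the minima and below all the maxima. Read inwards from the boundary, $\Sigma$ is built from a collar by adding a $0$-handle for each maximum, followed by $1$- and $2$-handles. Since $\Sigma$ has no closed components, we may select one $1$-handle for each $0$-handle so that these handles, together with the collar, again form a collar. Move the selected saddles slightly outwards. The part of $\Sigma$ outside an intermediate level is then a concordance, and the part inside is ribbon.

Applying this to Theorem~\ref{thm:1.1} gives a link concordant to $L$ with $\chi_h \geq \chi_r \geq 1$, whereas $\chi_h(L) = \chi_r(L) = -1$. Applying it to Theorem~\ref{thm:1.3} with $N > 51$ gives a link concordant to $L_N$ with $g_h \leq g_r \leq 2N$, whereas $g_r(L_N) \geq g_h(L_N) > 2N$.
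\end{proof}

\end{document}
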